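# Area-minimizing hypersurfaces near quadratic cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C^{p,q}$ be a quadratic cone with $p,q\ge6$, and let $k\ge 0$ be arbitrary. We prove that every singularity of an area-minimizing hypersurface close to $C^{p,q}\times\mathbb R^k$ is again modeled on a quadratic cylinder. We prove that every entire minimizer asymptotic to $C^{p,q}\times\mathbb R^k$ is $O(p+1)\times O(q+1)$-invariant, and we describe its singular set. Finally we show, in every dimension, that a solution of Plateau's problem with only such singularities becomes smooth after a small perturbation of its boundary.

## 1. Introduction

Write points of $\mathbb R^{n+1}=\mathbb R^{p+1}\times\mathbb R^{q+1}\times\mathbb R^k$ as $z=(x',x'',y)$, and put
$$\mathbf C=C^{p,q}\times\mathbb R^k=\{q|x'|^2=p|x''|^2\},\qquad G=O(p+1)\times O(q+1).$$

Edelen and Spolaor [ES] asked how the singularities of a minimal hypersurface determine those of nearby ones. They answered this for minimizing $\mathbf C$ with $k=0$: a nearby minimal hypersurface is a perturbation of the cone or of a leaf of its Hardt–Simon foliation. The corresponding entire hypersurfaces were classified by Simon and Solomon [SS].

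For $k\ge1$ the singularity is not isolated, and the following was known.

* **Uniqueness.** $\mathbf C$ is unique as a tangent cone if $p+q\ge7$ (Simon [Si94]), and for all minimizing $C^{p,q}$ if $k=1$ (Székelyhidi [Sz20], Firester–Tsiamis–Wang [FTW]).
* **Entire minimizers.** Those lying *on one side* of $\mathbf C$ are products of a leaf with $\mathbb R^k$ (Simon [Si21], Edelen–Székelyhidi [ESz]). Without one-sidedness there are others, such as the graphs of Bombieri–De Giorgi–Giusti [BDG].
* **Nearby singularities.** The singular set need not resemble $\mathbb R^k$ [Si23, Sz21], and [Sz21] gives a local classification under a symmetry assumption. The type of singularity can also change: Halavati and Spolaor [HaS] construct a stationary hypersurface asymptotic to $C^{3,3}\times\mathbb R$ with a $C^{4,3}$ point. They note that a local description remains largely open, even for quadratic cylinders.
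* **Generic regularity.** Minimizers are generically smooth for $n+1\le11$ (Hardt–Simon [HS85], Chodosh–Mantoulidis–Schulze [CMS], and those authors with Wang [CMSW]). These one-parameter arguments do not remove $C^{p,q}\times\mathbb R^k$ when $k\ge4$.

We call a rigid image of $\mathbf C$ an **admissible cylinder of type $(p,q)$** if $p,q\ge6$. There is no restriction on $k$. Closeness is defined in §2.

**Theorem A.** *For each admissible $\mathbf C$ of type $(p,q)$ there is $\varepsilon>0$ with the following property. If $M$ is a minimizing boundary that is $\varepsilon$-close to $\mathbf C$ in $B_1$, then every tangent cone at every singular point of $M\cap B_{1/2}$ is an admissible cylinder of some type $(p',q')$ with $p'\ge p$, $q'\ge q$.*

In particular, the singular set in $B_{1/2}$ has dimension at most $k$, and by [Si94] the tangent cone is unique at *every* point there.

**Theorem B.** *Let $M$ be an entire minimizing boundary having an admissible $\mathbf C$ as a tangent cone at infinity. After a rigid motion, $M$ is $G$-invariant, $M/R\to\mathbf C$ as $R\to\infty$, and $M=M'\times\mathbb R^{k-l}$, where one of the following holds.*

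1. *$M'$ is smooth and its unit normal satisfies $\nu_{y_1}>0$.*
2. *For each $i\le l$, $M'$ is invariant under $y_i\mapsto-y_i$, and $y_i\nu_{y_i}$ has a strict sign on $\{y_i\neq0\}$. Moreover $M'$ is smooth except possibly at the origin.*

*Every singular tangent cone of $M$ is admissible of a type $p'\ge p$, $q'\ge q$.*

We also show that $M$ is determined by a quadratic polynomial on $\mathbb R^k$ (Lemma 5.3).

**Theorem C.** *Let $\Gamma^{n-1}\subset\mathbb R^{n+1}$ be a smooth, closed, connected, oriented submanifold, with $n$ arbitrary. Suppose $\Gamma$ bounds an area-minimizing current $M$ that has an admissible tangent cone at each singular point. Then there are $\Gamma_i\to\Gamma$ in $C^\infty$, each bounding a unique area-minimizing current, such that these currents are smooth and converge to $M$.*

These results do not cover $\min(p,q)\le5$, and so they exclude the Simons cone $C^{3,3}$. They concern minimizers, whereas [ES] treats stationary varifolds. Theorem C does not settle generic regularity for arbitrary singularities.

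**Method.** The main difficulty is to compare two minimizers that are much closer to each other than to $\mathbf C$, without knowing their structure near the axis. In §3 we prove a two-sided curvature pinching for $G$-invariant minimizers. It yields an explicit supersolution of the Jacobi equation, and hence the strict stability that is a hypothesis in [Si21]. In §4 we interpolate between two barriers by a minimizer in *one more dimension*, which turns this linear estimate into a nonlinear one for arbitrary minimizers. Theorems B and A follow in §§5–6. Theorem C (§7) rests on a count: $\mathbf C$ carries $n+2$ independent Jacobi fields of degree at most $0$, while a singular point has only $n+1$ coordinates.

## 2. Preliminaries

A *minimizer* is a set $E$ of locally least perimeter, or its boundary $M$. We replace $E$ by its complement when convenient. Let $\nu$ be the outer normal, $A=d\nu$, $L=\Delta+|A|^2$, and $Q(v)=\int_M|\nabla v|^2-|A|^2v^2\ge0$. Ambient derivatives are written $\partial$.

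The *regularity scale* $\sigma(z)$ is the supremum of those $s$ for which $M\cap B_s(z)$ is smooth with $|A|\le1/s$. It is 1-Lipschitz and is continuous under convergence of minimizers. Besides the standard compactness and regularity theory we use three facts.

* **(F1)** [BG] An entire minimizer has connected regular part. Hence, by analyticity, two entire minimizing boundaries that share an open piece coincide. A positive superharmonic function on the regular part of a minimizer is bounded away from zero near each point of $M$.
* **(F2)** [Si87] If $E\subset E'$ are minimizers whose boundaries have disjoint regular parts, then their boundaries are disjoint.
* **(F3)** [CN] $\sigma^{-1}$, and hence $|A|$, lies in $L^s_{\rm loc}(M)$ for $s<7$.

Closed subsets of $M$ of codimension greater than 4 can be removed by cutoffs $\eta$ with $\int|\nabla\eta|^4\to0$.

From now on $p,q\ge6$. Put
$$m=p+q,\quad a=|x'|,\quad b=|x''|,\quad r=\sqrt{a^2+b^2},\quad t=\frac{qa^2-pb^2}{2\sqrt{pq}\,r},\quad E_0=\{t<0\}.$$
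The variables $(x'/a,x''/b,r,y)$ parametrize $\operatorname{reg}\mathbf C$, and $t$ is the signed distance from $\mathbf C$ to first order. We say $E$ is the *graph of $u$* on a region if $E=\{t<u\}$ there, and we write $\bar u$ for the $G$-average of $u$.

We say $E$ is *$\varepsilon$-close to $\mathbf C$ in $B_R$* if it agrees with $E_0$ in $B_R$ outside the $\varepsilon R$-neighborhood of $\mathbf C$. As $\varepsilon\to0$, such minimizers become smooth small graphs on compact subsets of $B_R\cap\{r>0\}$.

We fix a small $\theta=\theta(p,q,k)>0$ and set
$$\mathcal U_R=\mathbf C\cap\{r\ge\max(R,\theta|y|)\}.$$

A Jacobi field $v$ on $\operatorname{reg}\mathbf C$ is *tame* if $r^{-2}v^2$ is integrable near the axis $\{r=0\}$. By [Si21, §3], a tame field in a ball about $0$ is a sum of homogeneous tame fields, which are orthogonal in $L^2$ on concentric balls. Their degrees form a discrete set. From the spectrum of $S^p\times S^q$ (see [SS]), the fields of degree at most 1 are spanned by two families.

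* The $G$-invariant fields $v_f=r^\gamma(f-c\,r^2\Delta f)$, where $f(y)$ is a polynomial of degree at most 2 and $c=c(m)$. Here $\gamma\in(-\frac54,-1)$ is the larger root of $\gamma^2+(m-1)\gamma+m=0$. The degrees are $\gamma,\gamma+1,\gamma+2$.
* The fields $K\cdot\nu$, where $K$ is a Killing field. They have degrees $0$ and $1$, and zero $G$-average.

Fix a complement $\mathfrak k$ to the space of Killing fields tangent to $\mathbf C$. Every rigid image of $\mathbf C$ near $\mathbf C$ is $e^K\mathbf C$ for a small $K\in\mathfrak k$, and $K\cdot\nu$ vanishes on an open set only if $K=0$. If $E$ is $\varepsilon$-close to $\mathbf C$ with graph function $u$, then on fixed compact subsets of the graphical region $e^{-K}E$ is the graph of
$$u-K\cdot\nu+o(1)|K|\qquad\text{as }\varepsilon+|K|\to0.\tag{2.1}$$

## 3. Symmetric minimizers in a thin domain

Let $\varrho(y)=(1+\theta^2|y|^2)^{1/2}$ and $\Omega=\{r<\varrho\}$. For small $\theta$ this domain is strictly mean convex. We add a variable $w\in\mathbb R$.

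A *symmetric solution* is a $G$-invariant minimizer in $\Omega\times\mathbb R$ which, on the *collar* $\{\varrho/2\le r\le\varrho\}$, is a $C^2$ graph with
$$\varrho^{-1}|u|+|\partial u|+\varrho|\partial^2u|\le\varepsilon_0,$$
where $\varepsilon_0$ is a small constant. In this section $M$ is the boundary of a symmetric solution.

**Lemma 3.1.** *Suppose $\int_{M\cap B_R}v^2\le CR^{n+10}$ for $R\ge1$, and*
$$\int_M\varrho^{-2}v^2\eta^2\le5\int_Mv^2|\nabla\eta|^2$$
*for all compactly supported Lipschitz $\eta$ on $\mathbb R^{n+2}$. Then $v=0$.*

*Proof.* The growth bound allows the choice $\eta=(\varrho^2+\theta^2w^2)^{-(n+10)/2}$. It satisfies $|\nabla\eta|\le(n+10)\theta\eta/\varrho$, and $\theta$ is small. ∎

By invariance, $\nu_{x'}=\mu x'$ and $\nu_{x''}=-\tilde\mu x''$ for smooth functions $\mu,\tilde\mu$ on $\operatorname{reg}M$. The numbers $\mu$ and $-\tilde\mu$ are principal curvatures. The sets $\{a=0\}$ and $\{b=0\}$ have codimension $p+1$ and $q+1$ in $\operatorname{reg}M$.

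Put $\alpha=\nabla\log a$, $\beta=\nabla\log b$ and $\nu_a=a\mu$. Since $\Delta x'=0$ and $L\nu_{x'}=0$,
$$\Delta a=\frac pa,\qquad\nabla\mu=(A-\mu)\alpha,\qquad L\mu=-2\alpha\cdot\nabla\mu,\qquad L\nu_a=\frac p{a^2}\nu_a.\tag{3.1}$$
The same formulas hold with $(a,p,\mu,\alpha,A)$ replaced by $(b,q,\tilde\mu,\beta,-A)$.

**Proposition 3.2.** *We have $\mu,\tilde\mu>0$ and $-\tilde\mu\le A\le\mu$. Consequently $|A|\le C\min(\mu,\tilde\mu)\le C/r$, and $M$ is smooth where $r>0$.*

The second step below is modeled on the noncollapsing computations of Andrews [An] and Brendle [Br].

*Proof.* By symmetry it suffices to treat $\mu$. On the collar, $\mu$ is positive and is the largest principal curvature.

*Step 1: $\mu>0$.* Let $v$ be the negative part of $\nu_a$. By (3.1),
$$0\le Q(\eta v)=\int v^2|\nabla\eta|^2-p\int a^{-2}v^2\eta^2.$$
Lemma 3.1 gives $\mu\ge0$. Apply the strong maximum principle and Hopf's lemma to the Jacobi field $\mu x'_1$ on $\{x_1'>0\}$. They show that on each component of $\operatorname{reg}M$, either $\mu>0$ or $\mu\equiv0$.

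Every component meets the collar. Indeed, with $x=(x',x'',0)$ we have $\operatorname{div}_M(x/r^2)\ge(m-1)/r^2$. On a component missing the collar this gives $\int r^{-2}\eta^2\le\int|\nabla\eta|^2$, contradicting Lemma 3.1. So $\mu>0$.

*Step 2: $A\le\mu$.* Let $\lambda$ be the largest eigenvalue of $A$, which is locally semiconvex, and let $V=\lambda-\mu\ge0$. Work at a point with $a>0$ where $\lambda$ is twice differentiable. Choose a unit eigenvector $e$ for $\lambda$, and write $\alpha=\alpha_1e+\alpha^\perp$.

Extend $e$ to a unit field $Y$ with $\nabla_XY=-(X\cdot e)\alpha^\perp$ at this point. The function $A(Y,Y)$ touches $\lambda$ from below. Simons' identity $\Delta A=-|A|^2A$ and the Codazzi equations therefore give
$$L\lambda\ge-4\alpha^\perp\cdot\nabla\lambda-2\langle(\lambda-A)\alpha^\perp,\alpha^\perp\rangle.$$
By (3.1), $\nabla\lambda=\nabla V+(A-\mu)\alpha$ and $L\mu=2\langle(\mu-A)\alpha^\perp,\alpha^\perp\rangle-2V\alpha_1^2$. Hence
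$$LV\ge-4\alpha^\perp\cdot\nabla V-2V|\alpha^\perp|^2+2V\alpha_1^2.$$
Put $W=a^2V$ and $Z=W/\nu_a$. Using $\Delta a^2=2p+2a^2|\alpha|^2$, we obtain
$$LW\ge4a^2\alpha_1\nabla_eV+\Big(4\alpha_1^2+\frac{2p}{a^2}\Big)W=4\nu_a\alpha_1\nabla_eZ+\Big(\frac{4\alpha_1^2V}{\mu}+\frac{2p}{a^2}\Big)W.$$
With the last identity in (3.1), this gives
$$\operatorname{div}(\nu_a^2\nabla Z)\ge\nu_a^2\Big(\frac{pZ}{a^2}-\frac{4|\nabla Z|}a\Big).$$
By semiconvexity this inequality also holds in the sense of distributions.

Note that $Z=0$ on the collar. Test with $Z\eta^2$, where $\eta$ vanishes near $\{a=0\}\cup\operatorname{sing}M$. Since $4Z|\nabla Z|/a\le\frac45|\nabla Z|^2+5Z^2/a^2$ and $p\ge6$, we get
$$\int a^{-2}W^2\eta^2\le5\int W^2|\nabla\eta|^2.$$
Now $W\le2a^2|A|$ lies in $L^4_{\rm loc}$ by (F3), so the restriction on $\eta$ can be removed. Stability bounds $\int|A|^2$ on balls of radius $1/8$ centered outside the collar, which gives the growth bound of Lemma 3.1. Thus $W=0$.

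Finally, $\operatorname{tr}A=0$, $\mu\le1/a$ and $\tilde\mu\le1/b$ give the bound on $|A|$. Tangent cones at points with $r>0$ are therefore flat. ∎

**Proposition 3.3.** *On $\{ab>0\}$, the function $\Phi=(\mu+\tilde\mu)(ab)^{-3/2}$ satisfies*
$$L\Phi\le-\tfrac14(a^{-2}+b^{-2})\Phi,\qquad|\nabla\Phi|\le\tfrac52(a^{-1}+b^{-1})\Phi.$$
*Hence $Q(v)\ge\int r^{-2}v^2$ for $v\in C_c^1(\operatorname{reg}M)$.*

*Proof.* Let $D=\mu+\tilde\mu$ and $P=(\mu-A)/D$, so that $0\le P\le1$. By (3.1),
$$\nabla\log D=-P\alpha-(1-P)\beta,\qquad LD=2XD,\qquad X:=\langle P\alpha,\alpha\rangle+\langle(1-P)\beta,\beta\rangle.$$
We also have $-\nabla\log D\cdot(\alpha+\beta)=X+\alpha\cdot\beta$ and $\Delta\log a=p/a^2-|\alpha|^2$. For $\Phi=D(ab)^{-s}$ it follows that
$$\frac{L\Phi}\Phi=2(1+s)X+s(1+s)|\alpha+\beta|^2-s\Big(\frac p{a^2}+\frac q{b^2}\Big).$$
Both $X$ and $|\alpha+\beta|^2$ are at most $a^{-2}+b^{-2}$. For $s=\frac32$ we have $(s+1)(s+2)-6s=-\frac14$, which proves the first inequality. The gradient bound is immediate. The last claim follows from $Q(v)\ge-\int v^2L\Phi/\Phi$ and $a^{-2}+b^{-2}\ge4r^{-2}$. ∎

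This computation is the essential reason for the hypothesis $p,q\ge6$.

Call a positive function $g(y,w)$ *slowly varying* on a region if $r|\partial g|+r^2|\partial^2g|\le\sqrt\theta\,g$ there. For small $\theta$, the functions $\varrho^4$ and $\varrho^7/(\varrho^2+\theta^2w^2)$ are slowly varying on $\{r\le2\varrho\}$. So is $1+(\theta|y|)^5$ on $\{r\le\theta|y|\}$.

**Corollary 3.4.** *Let $g$ be slowly varying on $\Omega\times\mathbb R$. Let $v$ be locally Lipschitz on $\operatorname{reg}M$ and continuous up to $\{r=\varrho\}$, with $Lv\ge0$ and $0\le v\le C(1+r^{-2})$. If $v\le\Phi g$ on $\{r=\varrho\}$, then $v\le\Phi g$ everywhere.*

*Proof.* Proposition 3.3 gives $L(\Phi g)\le0$ for small $\theta$. For $s>1$, the function $f=(v-s\Phi g)_+$ is a subsolution that vanishes near $\{r=\varrho\}$. If $\eta$ vanishes near the axis, then
$$\int r^{-2}f^2\eta^2\le Q(\eta f)\le\int f^2|\nabla\eta|^2.$$
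Covering the axis by balls shows that $M\cap\{r<\tau\}$ has area $O(\tau^{m+1})$ in each unit ball. So $r^{-6}$ is locally integrable, and the restriction on $\eta$ can be removed. Lemma 3.1 gives $f=0$. ∎

**Remark 3.5.** Suppose $E$ is entire and $G$-invariant, with $E/R\to E_0$. Then $(E/R)\times\mathbb R$ is a symmetric solution for all large $R$. So Propositions 3.2 and 3.3 hold on all of $\partial E$. In particular $\sigma\ge cr$ there.

## 4. Linearizing the difference of two minimizers

We first need an explicit barrier, a variant of the subcalibration in [DP]. Let $F=r^3t$.

**Lemma 4.1.** *Where $g$ is slowly varying and $r>0$, the unit normal field of the level sets of $F/g$ has divergence of the same sign as $F$.*

*Proof.* Up to a constant factor $F=r^4\tau$, where $\tau=(qa^2-pb^2)/r^2\in[-p,q]$. On the unit sphere of $\mathbb R^{m+2}$,
$$|\nabla\tau|^2=T:=4(\tau+p)(q-\tau),\qquad\Delta\tau=2(q-p)-2(m+2)\tau.$$
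Therefore
$$\operatorname{div}\frac{\partial F}{|\partial F|}=\frac\tau r\cdot\frac{(2m-12)T+32\tau(m\tau+q-p)}{(16\tau^2+T)^{3/2}}.$$
The numerator is positive. For $|\tau|\ge1$ its second term is positive. For $|\tau|\le1$ its first term is at least $100m$ and its second is at least $-8m$. The derivatives of $g$ change the mean curvature of a level set by at most $C\sqrt\theta|\tau|/r$. ∎

By the divergence theorem, deleting from $E$ a bounded component of $E\cap\{F>g\}$ in this region strictly decreases perimeter. So does adding a bounded component of $\{F<-g\}\setminus E$.

**Lemma 4.2.** *Let $h(y,w)$ satisfy $\varrho^{i-1}|\partial^ih|\le\varepsilon$ for $0\le i\le3$. For small $\varepsilon$ there is a symmetric solution with boundary values $h$. For each $s>0$, once $\varepsilon$ is small enough it is a graph on $\{s\varrho\le r\le\varrho\}$, with scale-invariant $C^2$ norm tending to $0$ as $\varepsilon\to0$.*

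*Proof.* Minimize perimeter among sets equal to $\{t/r<h/\varrho\}$ outside $(\Omega\times\mathbb R)\cap B_R$. The largest minimizer is $G$-invariant. By Lemma 4.1, its boundary in $\Omega\times\mathbb R$ lies in $\{|F|\le17\varepsilon\varrho^4\}$. By strict mean convexity it attains the boundary values on $\{r=\varrho\}$.

At the scale $\varrho$, and away from the axis and from $\partial B_R$, these minimizers therefore converge to $\mathbf C\times\mathbb R$ with multiplicity one as $\varepsilon\to0$. Allard's interior and boundary theorems [Al] and Schauder estimates give the graphical bounds. Let $R\to\infty$. ∎

The next proposition is the main tool. The minimizers in it need not be symmetric, and $\delta_j$ may be much smaller than their distance from $\mathbf C$.

**Proposition 4.3.** *Let $\delta_j\to0$ be positive and let $d\le2$. Let $E_j,E_j'$ be entire minimizers that are $o(1)$-close to $\mathbf C$ in $B_R$, uniformly for $1\le R\le\delta_j^{-2}$. Suppose their graph functions satisfy*
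$$|u_j-\bar u_j|+|u_j'-\bar u_j|\le C\delta_jr^d\quad\text{on }\mathcal U_1\cap\{r\le\delta_j^{-3/2}\}.$$
*Then a subsequence of $(u_j'-\bar u_j)/\delta_j$ converges, locally smoothly on $\operatorname{reg}\mathbf C$, to a finite sum of homogeneous tame Jacobi fields of degree at most $d$.*

*Proof.* Only scales up to $O(1/\delta_j)$ are used, so we may absorb $C$ into $\delta_j$. Fix a small $\varepsilon>0$.

*Step 1: interpolation.* Let $h_j^0(y)$ be the restriction of $\bar u_j$ to $\partial\Omega$, cut off to zero between $\varrho=2/\delta_j$ and $\varrho=4/\delta_j$. Let $\chi$ be smooth with $\chi(s)=\pm1$ for $\pm s\ge1$. Put
$$h_j=h_j^0+m_j\,\chi(w/\varrho),\qquad m_j=\frac{3\varepsilon\delta_j\varrho^2}{\varepsilon+\delta_j\varrho}.$$
For large $j$, Lemma 4.2 (with $C\varepsilon$) gives a symmetric solution $N_j$ with boundary values $h_j$.

On $\{r=\varrho\}$ we have $\Phi\ge c\varrho^{-4}$ and $|\nu_w|\le C|\partial_wh_j|\le C\delta_j\varrho\,1_{\{|w|\le\varrho\}}$. Since $\nu_w$ is a bounded Jacobi field, Corollary 3.4 gives
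$$|\nu_w|\le C\delta_j\,\Phi\,\frac{\varrho^7}{\varrho^2+\theta^2w^2}\quad\text{on }\partial N_j.\tag{4.1}$$
Hence subsequential limits of translates of $N_j$, as $w\to\pm\infty$, have the form $N_j^\pm\times\mathbb R$. The sets $N_j^\pm$ are $G$-invariant minimizers in $\Omega$ with boundary values $h_j^0\pm m_j$.

Fix a compact subset of $\overline\Omega\cap\operatorname{reg}\mathbf C$. If $\varepsilon$ is small, $N_j$ is a small graph over this set for all $w$, and there $\Phi\le Cr^{-4}$. Integrating (4.1) in $w$ shows that the graph functions of $N_j^\pm$ satisfy
$$|u_j^+-u_j^-|\le C\delta_j\varrho^6r^{-4}\tag{4.2}$$
on this set. The constant $C$ depends neither on the set nor on $\varepsilon$.

*Step 2: trapping.* We claim that for large $j$ both $E_j$ and $E_j'$ lie between $N_j^-$ and $N_j^+$ in the bounded domain $\Omega\cap\{\varrho<1/\delta_j\}$. We prove $E_j\subset N_j^+$. The other inclusions are proved in the same way.

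On $\{r=\varrho\}$ the inclusion is strict, because $m_j\ge\frac32\min(\delta_j\varrho^2,\varepsilon\varrho)$.

For the face $\{\varrho=1/\delta_j\}$, which is empty if $k=0$, rescale by $\delta_j$. Then $\delta_jE_j\to E_0$. A subsequence of $\delta_jN_j^+$ converges to a minimizer $N$ in $\{r<\theta|y|\}$, which is a graph near $\{r=\theta|y|>0\}$ with positive boundary values.

For each $s>0$, the set $\{F<-s(1+(\theta|y|)^5)\}\setminus N$ is compactly contained in $\{r<\theta|y|\}$, since $|F|\le Cr^4$. By Lemma 4.1 it is empty. So $E_0\subset N$.

If $\partial N$ touched $\operatorname{reg}\mathbf C$, the strong maximum principle would force them to agree out to $\{r=\theta|y|\}$, which they do not. By (F2), $\partial N$ is disjoint from $\mathbf C$. The inclusion is therefore strict on this face too, for large $j$.

Thus, within the domain, $E_j\setminus N_j^+$ is compactly contained. By submodularity of perimeter, removing it from $E_j$ gives another entire minimizer. By (F1) that minimizer is $E_j$. This proves the claim.

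*Step 3: the limit.* Since $N_j^\pm$ are $G$-invariant, (4.2) bounds $u_j'-u_j\circ g$ for every $g\in G$. Outside $\Omega$ the hypothesis bounds these differences. They solve linear elliptic equations that converge to the Jacobi equation.

Averaging over $G$, we obtain a limiting Jacobi field $v$ with $|v|\le C\varrho^6r^{-4}$ in $\Omega$ and $|v|\le Cr^d$ on $\mathcal U_1$. It is tame because $m\ge12$. By polynomial growth its expansion is finite, and the bound on $\mathcal U_1$ excludes degrees above $d$. ∎

There is also a linear version.

**Lemma 4.4.** *Let $E$ be as in Remark 3.5, let $R_j\to\infty$, and let $d\le0$. Let $v_j$ be Jacobi fields on $\partial E/R_j$ with $|v_j|\le C_j(1+r^{-2})$ everywhere and $|v_j|\le r^d$ over $\mathcal U_1$. Then a subsequence converges as in Proposition 4.3.*

*Proof.* Corollary 3.4 gives $|v_j|\le C\Phi\varrho^4$ in $\Omega$. Conclude as in Step 3. ∎

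## 5. Entire minimizers

### Rotational symmetry

**Lemma 5.1.** *A minimizing cone sufficiently close to $\mathbf C$ is a rotation of $\mathbf C$.*

*Proof.* Suppose $E_j'\to E_0$ are counterexamples. Among the rotations that keep $E'_j$ in a fixed small neighborhood of $E_0$, choose one that minimizes $\delta_j=\sup_{\mathcal U_1}|u_j'|/r$ up to a factor 2. By (F1), $\delta_j>0$ and the rotated cones still converge to $E_0$.

By Proposition 4.3 with $E_j=E_0$, the functions $u_j'/\delta_j$ subconverge to a tame field of degree 1. This field is $K\cdot\nu$ for an infinitesimal rotation $K$. By (2.1), a further rotation reduces $\delta_j$ to $o(\delta_j)$, a contradiction. ∎

Now let $M=\partial E$ be as in Theorem B. Its tangent cones at infinity form a connected set. By Lemma 5.1 they are all rotations of $\mathbf C$.

**Proposition 5.2.** *After a rigid motion, $E$ is $G$-invariant and $E/R\to E_0$.*

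*Proof.* Fix a small $\varepsilon_1$. For large $R$, let $\mathcal C_R$ be the set of rigid images $\mathbf C'$ of $\mathbf C$ to which $E$ is $\varepsilon_1$-close in $B_{100R/\theta}$. For $\mathbf C'\in\mathcal C_R$ use coordinates adapted to $\mathbf C'$, centered at the point of its axis nearest $0$. Define the asymmetry
$$\operatorname{as}(\mathbf C',R)=R^{-1}\sup\{|u-\bar u|:R/2\le r\le4R,\ \theta|y|\le4R\},$$
and let $\delta(R)$ be its infimum over $\mathcal C_R$. Then $\delta(R)\to0$.

Let $\operatorname{dist}_R$ be the least value of $|O-1|+|c|/R$ over rigid motions $z\mapsto Oz+c$ taking one cylinder to another. Since $K\cdot\nu$ has zero $G$-average, (2.1) gives
$$\operatorname{dist}_R(\mathbf C',\mathbf C'')\le C\big(\operatorname{as}(\mathbf C',R)+\operatorname{as}(\mathbf C'',R')\big),\qquad R'\in\{R,2R\}.\tag{5.1}$$
In particular, at scale $R\to\infty$, $E$ is $o(1)$-close to any cylinder whose asymmetry is $o(1)$.

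Suppose $\delta(R)>0$ for arbitrarily large $R$. Choose $R_j\to\infty$ such that $\delta_j=\delta(R_j)>0$ and $\delta(R)\le2\delta_j$ for all $R\ge R_j$. Rescale $R_j$ to 1, and choose cylinders with $\operatorname{as}(\mathbf C_{j,i},2^i)\le3\delta_j$ for $i\ge0$. Move $\mathbf C_{j,0}$ to $\mathbf C$.

By (5.1), $\operatorname{dist}_{2^i}(\mathbf C_{j,i},\mathbf C)\le C(1+i)\delta_j$. So the rescaled sets $E_j$ are $o(1)$-close to $\mathbf C$ at all scales from 1 to $\delta_j^{-2}$. By (2.1), on $\mathcal U_1$ in this range,
$$|u_j-\bar u_j|\le C\delta_j\,r(1+\log r).$$
Apply Proposition 4.3 with $E_j'=E_j$ and $d$ slightly larger than 1. The limit of $(u_j-\bar u_j)/\delta_j$ has zero $G$-average and degrees at most 1, so it equals some $K\cdot\nu$. By (2.1), $\operatorname{as}(e^{\delta_jK}\mathbf C,1)=o(\delta_j)$. This contradicts the definition of $\delta_j$.

Hence $\delta(R)=0$ for all large $R$. By (5.1), the infimum is attained by a single cylinder for all large dyadic $R$, and $E$ is asymptotic to it. Move this cylinder to $\mathbf C$. For each $g\in G$, the sets $gE$ and $E$ then agree near an open piece of $M$, so they coincide by (F1). ∎

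### Reflection symmetry

Fix a smooth nonzero function $\omega(r,y)\ge0$, radial in $y$ and supported in $\{1<r<2,\ |y|<1\}$. For a $G$-invariant $E$ with graph function $u(r,y)$, put
$$f_E(y)=\int u(r,y+y')\,\omega(r,y')\,dr\,dy',\qquad|y|\le1.$$
This operation sends $v_f$ to $c_0f+c_1\Delta f$, where $c_0>0$.

**Lemma 5.3.** *There is $\varepsilon>0$ such that a $G$-invariant entire minimizer $E$, which is $\varepsilon$-close to $\mathbf C$ in $B_R$ for all $R\ge1$, is determined among such minimizers by the 2-jet of $f_E$ at $0$.*

*Proof.* Otherwise take $E_j\neq E_j'$ with equal jets and $\varepsilon\to0$. Let $\delta_j=\sup_{\mathcal U_1}|u_j'-u_j|/r>0$. Choose a point, with $r=R_j$, at which the quotient is at least $\delta_j/2$. After rescaling by $R_j$, Proposition 4.3 yields a nonzero limit $v_f$.

If $R_j\to\infty$, then $|v_f|\le r$ on the whole cone $\{r\ge\theta|y|\}$. This is impossible near $0$, because the degrees of $v_f$ are less than 1. So $R_j$ is bounded, and we get a nonzero limit $v_f$ without rescaling. But then $c_0f+c_1\Delta f$ has zero 2-jet, so $f=0$, a contradiction. ∎

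We return to $E$, normalized by Proposition 5.2. Split off all directions $e\in\mathbb R^k$ with $\nu_e:=\nu\cdot e\equiv0$. We may thus assume there are none, and that $k\ge1$. Write $u_R$ for the graph function of $E/R$, and $f_R=f_{E/R}$. On compact sets, $\partial_eu_R$ equals $-\nu_e$ times a factor that tends smoothly to 1.

> **(∗)** For any $R_j\to\infty$ and unit vectors $e_j$, a subsequence of $\partial_{e_j}u_{R_j}/\sup_{\mathcal U_1}|\partial_{e_j}u_{R_j}|$ converges to $r^\gamma\ell(y)$, where $\ell\ne0$ is affine.

Convergence follows from Lemma 4.4 with $d=0$. To see that $\ell\neq0$, suppose half the supremum is attained at points with $r\to\infty$. Rescaling at those points gives a nonzero field $r^\gamma\ell$ that is bounded on $\{r\ge\theta|y|\}$. This is impossible, since $\gamma+1<0$.

**Case 1: $\ell(0)\neq0$ for some sequence.** Call a pair $(e,R)$ *positive* if
$$|\nabla\partial_ef_R(0)|<\tfrac\theta4\,\partial_ef_R(0).$$
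Replacing $R_j$ by a small fixed multiple, and $e_j$ by $\pm e_j$, we may assume that $(e_j,R_j)$ is positive.

By (∗) there is $R_0$ with the following property. If $R\ge R_0$ and $(e,R)$ is positive, then $\partial_eu>0$ on $\mathcal U_R\cap\{r\le2R\}$, and $(e,R/2)$ is positive. Indeed, any limit satisfies $|\nabla\ell|\le\frac\theta4\ell(0)$, and halving the scale replaces $\ell(y)$ by a positive multiple of $\ell(y/2)$.

Iterate downward from $R_j$, and let $e$ be a limit of the $e_j$. We get $\nu_e\le0$ over $\mathcal U_{2R_0}$. Now apply Corollary 3.4 to $(\nu_e)_+$ at a large scale, with $g=s\varrho^4$ and $s\to0$. It gives $\nu_e\le0$ everywhere. By the strong maximum principle, $\nu_e<0$ on $\operatorname{reg}M$.

Since $-\nu_e$ is superharmonic, (F1) bounds it locally away from zero. So $M$ is locally a Lipschitz graph, and hence smooth. This is alternative 1 of Theorem B.

**Case 2: $\ell(0)=0$ for every sequence.** Let $H_R=\nabla^2f_R(0)$. By (∗), $H_R$ is invertible for large $R$, and
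$$|e\cdot(\nabla f_R(y)-H_Ry)|\le o(1)|H_Re|\qquad\text{for all }e\text{ and }|y|\le1.$$
Thus $|H_R^{-1}\nabla f_R(y)-y|=o(1)$ on the unit ball. By Brouwer's theorem $f_R$ has a critical point there.

Fix a large $R$, translate this point to $0$, and diagonalize the Hessian at it. Each reflection $y_i\mapsto-y_i$ preserves the 2-jet of $f_R$. By Lemma 5.3 it preserves $E$.

Now $\partial_iu$ is odd in $y_i$ and even in the other variables, so its limits in (∗) are nonzero multiples of $r^\gamma y_i$. The convergence is in $C^1$. Hence $y_i\partial_iu$ has one sign on $\mathcal U_R$ for large $R$.

Apply Corollary 3.4, as in Case 1, to the part of $\nu_{y_i}$ on $\{y_i>0\}$ that has the wrong sign, extended by zero. It follows that $y_i\nu_{y_i}$ has a strict sign on $\{y_i\ne0\}$, and that $M$ is smooth there. By Proposition 3.2, only the origin can be singular. This is alternative 2.

### The singular point

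Minimal hypersurfaces of spheres with all coordinate reflection symmetries were studied in [WW]. Adding monotonicity makes them rigid.

**Lemma 5.4.** *Let $E$ be a minimizing cone invariant under all coordinate reflections. Suppose that none of the functions $z_i\nu_i$ changes sign. Then $\partial E$ is the product of a quadratic cone and a Euclidean factor. The three groups of variables are those for which $z_i\nu_i$ is positive, negative, or identically zero.*

*Proof.* Split off the variables with $\nu_i\equiv0$. Let $\Sigma$ be the regular part of the link, which is connected, and let $d=\dim\Sigma$. By reflection symmetry, $\mu_i=\nu_i/z_i$ is smooth on $\Sigma$. By the maximum principle and Hopf's lemma it never vanishes.

On $\Sigma$ we have $\Delta z_i=-dz_i$ and $\Delta\nu_i=-|A|^2\nu_i$. For $\eta\in C_c^1(\Sigma)$, compute $\int|\nabla(\eta\nu_i)|^2$ and $\int|\nabla(\eta z_i)|^2$ using each of these two equations. This gives
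$$\int z_i^2|\nabla(\eta\mu_i)|^2=\int\nu_i^2\big(|\nabla\eta|^2+(|A|^2-d)\eta^2\big),$$
$$\int\nu_i^2|\nabla(\eta/\mu_i)|^2=\int z_i^2\big(|\nabla\eta|^2-(|A|^2-d)\eta^2\big).$$
Add these and sum over $i$. Since $|z|=|\nu|=1$, the right sides total $2\int|\nabla\eta|^2$. Letting $\eta\to1$ shows that each $\mu_i$ is constant.

Thus $\nu=\Lambda z$ for a constant diagonal matrix $\Lambda$. Differentiating shows that $\Lambda$ preserves $T\Sigma$, and hence also $\operatorname{span}(z,\Lambda z)$. Taking a point with all $z_i\neq0$, we see that $\Lambda$ has at most two eigenvalues. They have opposite signs because $z\cdot\Lambda z=0$. So the link is a product of two round spheres, and minimality fixes their radii. ∎

In alternative 2, suppose the origin is singular. Every tangent cone there satisfies the hypotheses of Lemma 5.4. It also inherits $|A|\le C\min(\mu,\tilde\mu)$, so $\mu$ and $\tilde\mu$ do not vanish identically on it. The $x'$ variables therefore belong to the positive group and the $x''$ variables to the negative group. Hence $p'\ge p$ and $q'\ge q$. **This proves Theorem B.** ∎

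## 6. Proof of Theorem A

A *model* is an entire minimizer with an admissible tangent cone at infinity.

**Proposition 6.1.** *Let minimizers $M_j$ converge to $\mathbf C$ in $B_1$. Let $z_j\in M_j$ converge to a point of $B_1$, and let $s_j\to0$. Then every limit of $(M_j-z_j)/s_j$ is either a hyperplane or a model whose cone at infinity has a type $p'\ge p$, $q'\ge q$.*

*Proof.* Fix $n$ and use induction on $k$. If $\lim z_j$ is a regular point of $\mathbf C$, the limit is a hyperplane. Otherwise we may translate so that $z_j=0$.

Fix a small $s_0$, and fix $\varepsilon$ so that Lemma 5.1 applies to $2\varepsilon$-close cones. Let $\rho_j$ be the least $\rho\ge0$ such that $M_j$ is $\varepsilon$-close to a rotation of $\mathbf C$ in $B_s$ for every $s\in(\rho,s_0]$. Then $\rho_j\to0$.

If $\rho_j/s_j$ is bounded, Lemma 5.1 shows that the limit has a rotation of $\mathbf C$ as a cone at infinity.

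Otherwise pass to a subsequence with $s_j/\rho_j\to0$ and $M_j/\rho_j\to M'$. Then $M'$ has a rotation of $\mathbf C$ as a cone at infinity. By the choice of $\rho_j$, it is not itself a rotation of $\mathbf C$. By monotonicity, a tangent cone $\mathbf C'$ of $M'$ at $0$ has smaller density than $\mathbf C$.

By Theorem B, $\mathbf C'$ is a hyperplane or is admissible with $p'\ge p$, $q'\ge q$ and $k'<k$. Choose $s_j\ll\rho_j'\ll\rho_j$ with $M_j/\rho_j'\to\mathbf C'$, and apply Allard's theorem or the inductive hypothesis. ∎

Suppose Theorem A fails. Then there are $M_j\to\mathbf C$ having singular tangent cones $T_j$, at points of $B_{1/2}$, that are not of the asserted form. A subsequence of the $T_j$ converges to a singular cone $T$. By a diagonal argument, $T$ is a limit as in Proposition 6.1, so $T$ is of the asserted form. By Lemma 5.1, so is $T_j$ for large $j$. This is a contradiction. ∎

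## 7. Proof of Theorem C

For two minimizers $M,M'$ and $z\in M$, put
$$d(z)=\min\{\operatorname{dist}(z,M'),\sigma(z)\},$$
where $\sigma$ is the regularity scale of $M$.

### Local estimates for differences

**Lemma 7.1.** *Let $M$ be a model. A Jacobi field on $\operatorname{reg}M$ with $|v|\le C\sigma^{-2}$ is zero. An entire minimizer $M'$ with $d\le C\sigma^{-2}$ equals $M$.*

*Proof.* Normalize $M$ by Theorem B, and recall that $\sigma\ge cr$. Every cone at infinity of $M'$ contains $\mathbf C$, and so equals it by (F1). Hence $|u'-u|\le Cr^{-2}$ on $\mathcal U_R$ for large $R$.

Suppose $M'\neq M$. Then there are $R_j\to\infty$ such that $r^{3/2}|u'-u|$ attains a positive maximum over $\mathcal U_{R_j}$ at a point with $r=R_j$. Rescaling, Proposition 4.3 gives a nonzero tame field with degrees at most $-\frac32<\gamma$. There is no such field. The argument for $v$ is the same, using Lemma 4.4. ∎

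**Lemma 7.2.** *Let $M_j,M_j'$ be minimizers in an open set. Suppose $M_j$ converges to a minimizer with an admissible tangent cone at each singular point. Then there are no points $z_j\in M_j$, in a compact subset, such that $d(z_j)>0$, $\sigma(z_j)\to0$, and for every fixed $T$ and all large $j$,*
$$\sigma^2d\le2\sigma(z_j)^2d(z_j)\quad\text{on }M_j\cap B_{T\sigma(z_j)}(z_j).$$

*Proof.* Rescale about $z_j$ by $\sigma(z_j)$. By Proposition 6.1, applied after a slower rescaling about $\lim z_j$, the $M_j$ subconverge to a model with $\sigma(0)=1$.

If $d(z_j)/\sigma(z_j)$ stays bounded away from zero, the limit of the $M_j'$ contradicts Lemma 7.1. If it tends to zero, then by (F1) the $M'_j$ converge to the same model. The normalized heights of $M_j'$ over $M_j$ then converge to a Jacobi field with $|v(0)|=1$ and $|v|\le2\sigma^{-2}$. This also contradicts Lemma 7.1. ∎

It follows that if $M,M'$ are minimizers in $B_{10}$ and $M$ is sufficiently close to $\mathbf C$, then
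$$\sup_{B_{1/2}}\sigma^2d\le C\sup_{B_1}\sigma^nd.\tag{7.1}$$
Indeed, at a positive maximum of $(1-|z|)^{n-2}\sigma^2d$ on $M\cap B_1$, Lemma 7.2 forces $\sigma\ge c(1-|z|)$.

Put $I(\rho)=\rho^{-n}\sup_{M\cap B_\rho}\sigma^nd$. For a Jacobi field $v$, define $I_v$ in the same way with $|v|$ in place of $d$.

**Lemma 7.3.** *For each small $\kappa>0$ there is $\varepsilon>0$ with the following property. If $M$ and $M'$ are each $\varepsilon$-close in $B_{10}$ to some rotation of $\mathbf C$, then*
$$I(\kappa)\ge\kappa^{1/4}I(1)\quad\Longrightarrow\quad I(\kappa^2)\ge\kappa^{1/4}I(\kappa).$$

*Proof.* Take counterexamples with $\varepsilon\to0$. If the two limit cones differ, then $I(\rho)\to c\rho$ with $c>0$, which violates the hypothesis. So the limits agree.

By (7.1), the heights divided by $I(\kappa)$ converge to a Jacobi field $v$, tame in $B_{1/2}$, with $I_v(\kappa)=1$. Write $\|v\|_\rho^2=\rho^{-n}\int_{B_\rho}v^2$. Applying (7.1) at the scales $1$ and $\kappa^2$ gives
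$$\|v\|_{1/2}\le C\kappa^{-1/4},\qquad\|v\|_{\kappa^2/2}\le C\kappa^{1/4}.$$
No degree lies in $(0,\frac34)$. Interior estimates and orthogonality therefore give
$$1\le C\|v\|_{2\kappa}\le C\|v\|_{\kappa^2/2}+C\kappa^{3/4}\|v\|_{1/2}\le C\kappa^{1/4}.$$
This is false for small $\kappa$. ∎

### Dependence on the boundary

Let $M$ be as in Theorem C. We may assume it is singular. By [HS79], it has multiplicity one and connected regular part, and it is smooth up to $\Gamma$.

Remove a thin collar from $M$, and keep the names $M$ and $\Gamma$. It suffices to prove the theorem for this smaller hypersurface. It is the unique minimizer for its boundary, by unique continuation from the removed collar. It also has the following property.

> **(N)** A Jacobi field on $\operatorname{reg}M$ with $v|_\Gamma=0$ and $\int\sigma^{-2}v^2<\infty$ is zero.

To see this, use cutoffs $\eta_s=\eta(\sigma/s)$, for which $Q(\eta_sv)=\int v^2|\nabla\eta_s|^2\to0$. By stability of the original hypersurface and the Cauchy–Schwarz inequality, the extension of $v$ by zero is a weak Jacobi field there. It vanishes on the collar, so it is zero.

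For $\varphi\in C^\infty(\Gamma)$, let $M_\varphi$ be a minimizer with boundary $\{z+\varphi(z)\nu(z):z\in\Gamma\}$. As $\varphi\to0$ we have $M_\varphi\to M$, smoothly near $\Gamma$ by [Al]. By Theorem A, all singularities of $M_\varphi$ are admissible for small $\varphi$.

**Lemma 7.4.** *For $\varphi,\varphi'$ in a neighborhood $\mathcal P$ of $0$:*

1. *$Q(v)\ge c\int_{M_\varphi}\sigma^{-2}v^2$ for all $v$ compactly supported in the interior regular part of $M_\varphi$.*
2. *The pair $(M_\varphi,M_{\varphi'})$ satisfies $\sigma^2d\le C\|\varphi-\varphi'\|_{C^3}$. In particular $M_\varphi$ is unique.*

*Proof.* (1) On models this inequality holds with a constant $c(n)$, by Theorem B and Remark 3.5.

For large $T$, choose a partition of unity $\sum\chi^2=1$ as follows. Each $\chi$ is supported where $T^{i-1}\le\sigma\le T^{i+1}$ for some integer $i$, and in a cube of size comparable to $T^{i+2}$. Using cutoffs in $\log\sigma$ and in space, we can arrange that $\sum|\nabla\chi|^2\le C(\log T)^{-2}\sigma^{-2}$.

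By Proposition 6.1, when $T^i$ and $\varphi$ are small, the support of $\chi$ is, after rescaling, smoothly close to a piece of a model. On the remaining pieces we use $Q\ge0$. The identity $Q(v)=\sum Q(\chi v)-\sum\int|\nabla\chi|^2v^2$ then gives, for some fixed $s_1>0$,
$$\int\sigma^{-2}v^2\le CQ(v)+C\int_{\{\sigma\ge s_1\}}v^2.$$
If (1) failed, there would be $\varphi_j\to0$ and $v_j$ with $\int\sigma^{-2}v_j^2=1$ and $Q(v_j)\to0$. By the last inequality and Rellich's theorem, the $v_j$ would subconverge to a nonzero function. Since $Q\ge0$, it would be a Jacobi field, contradicting (N).

(2) Suppose $\varphi_j,\varphi_j'\to0$ and $\delta_j=\sup\sigma^2d\gg\|\varphi_j-\varphi'_j\|_{C^3}$. By Lemma 7.2, the supremum is attained where $\sigma\ge c$. Write both hypersurfaces as normal graphs over compact subsets of $\operatorname{reg}M$, including $\Gamma$. The difference of the graph functions, divided by $\delta_j$, subconverges to a nonzero Jacobi field with $|v|\le C\sigma^{-2}$ and $v|_\Gamma=0$. By (F3) this contradicts (N). ∎

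Fix $\varphi_0\in\mathcal P$. Let $H$ be the space of functions on $M_{\varphi_0}$ with zero boundary values and finite energy $\int|\nabla v|^2+\sigma^{-2}v^2$. The cutoffs $\eta_s$ show that compactly supported functions are dense in $H$. By Lemma 7.4(1) and $|A|\le1/\sigma$, the form $Q$ is coercive on $H$.

So each $\psi\in C^\infty(\Gamma)$ determines a unique finite-energy Jacobi field $v_\psi$, whose boundary value is the normal component of the variation $\psi\nu$. Every smooth boundary value arises in this way.

Suppose $\varphi_j,\varphi_j'\to\varphi_0$ and $(\varphi_j'-\varphi_j)/\delta_j\to\psi$. By Lemma 7.4(2) and (F3), the height of $M_{\varphi_j'}$ over $M_{\varphi_j}$, divided by $\delta_j$, then converges to $v_\psi$.

### Exciting $n+2$ modes

Let $z_0$ be a singular point of $M_{\varphi_0}$, and let $\rho_j\to0$ be scales with $(M_{\varphi_0}-z_0)/\rho_j\to\mathbf C$. Center the quantity $I$ at $z_0$.

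**Lemma 7.5.** *If $\kappa$ is small, then for $\rho=\rho_j$ with $j$ large there is a subspace $\mathcal W\subset C^\infty(\Gamma)$ of dimension $n+2$ such that*
$$I_{v_\psi}(\kappa\rho)>\kappa^{1/4}I_{v_\psi}(\rho)\qquad\text{for all }\psi\in\mathcal W\setminus\{0\}.$$

*Proof.* The tame fields on $\mathbf C$ of degree at most $0$ are spanned by $r^\gamma$, the $k$ fields $r^\gamma y_i$, and the $m+2$ translation fields. They form a space $\mathcal J$ of dimension $n+2$. On $\mathcal J$ we have $I_J(\kappa)\ge cI_J(1)$, with $c$ independent of $\kappa$.

It therefore suffices to approximate each $J\in\mathcal J$ by rescaled fields $v_\psi$, in $L^2$ on $B_2$. Interior estimates then give convergence of $I(1)$ and $I(\kappa)$. We work on the rescaled hypersurface $M_j$, where the scale-invariant inequality of Lemma 7.4(1) still holds.

Cut $J$ off near $\{r\le s\}$, and transplant the result $J_s$ to $M_j\cap B_4$. Then
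$$\limsup_{j\to\infty}\int_{B_3}\sigma^2(LJ_s)^2\le Cs^{2\gamma+m-1},$$
which tends to zero with $s$. Solve $L\zeta=-1_{B_3}LJ_s$ in $H$. Then $v=J_s+\zeta$ is a finite-energy Jacobi field in $B_3$, and it is as close to $J$ in $L^2$ as we wish.

It remains to approximate $v$ in $L^2(M_j\cap B_2)$ by fields $v_\psi$. We use the Lax–Malgrange duality argument. Let $f\in L^2(M_j\cap B_2)$ be orthogonal to every $v_\psi$, and solve $L\xi=f$ in $H$. By Green's formula, $\xi$ has zero Cauchy data on the boundary.

Every component of $\operatorname{reg}M_j\setminus\overline B_2$ reaches the boundary. Otherwise it would be a bounded varifold, stationary outside $\overline B_2$, that violates the convex hull property. By unique continuation, $\xi$ is supported in $\overline B_2$. Hence $\int fv=\int\xi\,Lv=0$. So $v$ lies in the closure of the fields $v_\psi$. ∎

### Conclusion

Let $\Theta_0$ be the density of $M_{\varphi_0}$ at $z_0$. Let $\mathcal S$ be the set of pairs $(\varphi,z)$, in a small closed neighborhood of $(\varphi_0,z_0)$, for which $M_\varphi$ has density at least $\Theta_0$ at $z$. By upper semicontinuity of density, $\mathcal S$ is closed.

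Fix $\kappa$ and $\varepsilon$ as in Lemmas 7.3 and 7.5. Choose $\rho$ small as in Lemma 7.5, and then shrink the neighborhood. For $(\varphi,z)\in\mathcal S$, the density ratios of $M_\varphi$ at $z$ are nearly constant at all scales up to a large multiple of $\rho$. So $M_\varphi-z$ is close to a cone at each of these scales, and it is close to $\mathbf C$ at scale $\rho$. By Lemma 5.1 and continuity in $s$, the hypersurface $(M_\varphi-z)/s$ is $\varepsilon$-close in $B_{10}$ to a rotation of $\mathbf C$ for every $s\le\rho$.

We claim that, after shrinking the neighborhood once more,
$$\|\varphi-\varphi'\|_{C^3}\le C|z-z'|\quad\text{whenever }(\varphi,z),(\varphi',z')\in\mathcal S\text{ and }\varphi'-\varphi\in\mathcal W.\tag{7.2}$$
If not, there are such pairs converging to $(\varphi_0,z_0)$ with $|z_j-z_j'|=o(\delta_j)$, where $\delta_j=\|\varphi_j'-\varphi_j\|_{C^3}$. Compare $M_{\varphi_j}-z_j$ with $M_{\varphi_j'}-z_j'$. They satisfy $\sigma^2d\le C\delta_j$, and their normalized difference subconverges to $v_\psi$ for some nonzero $\psi\in\mathcal W$.

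By Lemma 7.5, $I(\kappa\rho)>\kappa^{1/4}I(\rho)>0$ for large $j$. Iterating Lemma 7.3 gives $I(\kappa^i\rho)\ge\kappa^{i/4}I(\rho)$ for all $i$. But the origin is singular, so $d(z)\le\sigma(z)\le|z|$, and therefore $I(s)\le s$. This is a contradiction for large $i$, and (7.2) follows.

Let $\mathcal Z$ be the projection of $\mathcal S$ to $\mathcal P$. It is closed. By (7.2), its intersection with each translate of $\mathcal W$ is a Lipschitz image of a subset of $\mathbb R^{n+1}$. Since $\dim\mathcal W=n+2$, this intersection has measure zero. So $\mathcal Z$ is nowhere dense.

Only finitely many densities $\Theta_0$ occur. For each of them, by separability, countably many sets $\mathcal S$ cover all singular pairs of that density. Thus the set of $\varphi\in\mathcal P$ for which $M_\varphi$ is singular is meager. By Baire's theorem, $M_\varphi$ is smooth for a dense set of $\varphi\in\mathcal P$. Letting $\varphi$ and the width of the removed collar tend to zero proves Theorem C. ∎
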